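# A sharp criterion for counting determinant values on lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda<\mathrm M_n(\mathbb R)$, $n\ge2$, be a lattice whose determinants do not all lie in one multiple of $\mathbb Z$. We give a necessary and sufficient condition for the number of nonsingular $v\in\Lambda$ with $\|v\|<T$ and $a<\det v<b$ to follow the volume prediction for all $a<b$. The condition can fail only if the determinant form of $\Lambda$ is approximated by split rational forms at a stretched-exponential rate. We also prove an asymptotic formula for the singular points of every such lattice, with no further hypothesis. The norm is arbitrary. These results extend the theorems of Kim and Oh, which require a polynomial Diophantine condition and, for singular points, a noncoincidence condition. For $n=2$, they replace the hypothesis of Eskin, Margulis and Mozes in signature $(2,2)$ by the optimal one.

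## 1. Introduction

The quantitative Oppenheim problem asks whether the values of an irrational indefinite quadratic form at integer points are distributed as volume predicts [DM, EMM1, EMM2, Ki]. Kim and Oh [KO1] took up the same question for the determinant and answered it under a polynomial Diophantine condition. Here we determine exactly when the prediction is correct.

Let $n\ge2$, $N=n^2$ and $d=n(n-1)$. Fix any norm $\|\cdot\|$ on $\mathrm M_n(\mathbb R)$. For a lattice $\Lambda<\mathrm M_n(\mathbb R)$, put
$$
N_\Lambda(a,b;T)=\#\{v\in\Lambda:\|v\|<T,\ a<\det v<b\},
$$
and let $N_\Lambda^\times(a,b;T)$ count only those $v$ with $\det v\ne0$. The volume prediction is $\mathsf m(a,b)T^d$, where
$$
\mathsf m(a,b)=\frac{C_{\|\cdot\|}}{\operatorname{covol}\Lambda}(b-a),\qquad C_{\|\cdot\|}=\omega\{\|v\|<1\},
$$
and $\omega=dv/d(\det v)$ is the Leray measure on the matrices of rank $n-1$.

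Write $\Lambda=g\mathbb Z^N$ and $F=\det\circ g$. As in [KO1], the lattice is *determinant-rational* if $\det(\Lambda)$ lies in a multiple of $\mathbb Z$. This holds exactly when $F$ is proportional to a rational form [KO1, Theorem 2.7].

### 1.1. The nonsingular counting theorem

We consider forms of degree $n$ on $\mathbb R^N$ up to scalars. The angle between two coefficient lines is denoted by $\operatorname{dist}$. The height $\operatorname{ht}(P)$ of a rational form is the length of its primitive integral coefficient vector.

Let $\mathscr S$ be the set of *split* forms $\det\circ x$, $x\in\mathrm{GL}_N(\mathbb Q)$. By Katznelson's theorem [Ka], for $P\in\mathscr S$ the number
$$
\kappa(P)=\limsup_{T\to\infty}\frac{\#\{x\in\mathbb Z^N:|x|<T,\ P(x)=0\}}{T^d\log T}
$$
is positive and finite. If $\Lambda$ is not determinant-rational, define its *excess* by
$$
\mathfrak e(\Lambda)=\limsup_{P\in\mathscr S,\ P\to F}\ \kappa(P)\log\frac1{\operatorname{dist}(F,P)}\in[0,\infty].
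$$
A change of basis alters $\mathfrak e(\Lambda)$ by at most a positive finite factor.

**Theorem 1.1.** *Let $\Lambda<\mathrm M_n(\mathbb R)$ be a lattice that is not determinant-rational. Then*
$$
N_\Lambda^\times(a,b;T)\sim\mathsf m(a,b)\,T^d\quad\text{for all }a<b \tag{1.1}
$$
*if and only if $\mathfrak e(\Lambda)=0$. More precisely, there is $c_0=c_0(g,\|\cdot\|)\ge1$ such that, for every $a<b$:*

1. $\liminf_{T\to\infty}T^{-d}N^\times_\Lambda(a,b;T)=\mathsf m(a,b)$;
2. $\limsup_{T\to\infty}T^{-d}N^\times_\Lambda(a,b;T)\le\mathsf m(a,b)+c_0\,\mathfrak e(\Lambda)$;
3. $\limsup_{T\to\infty}T^{-d}N^\times_\Lambda(a,b;T)\ge\mathsf m(a,b)+c_0^{-1}\mathfrak e(\Lambda)$ *if* $a<0<b$;
4. $N^\times_\Lambda(a,b;T)=o(T^d\log T)$.

### 1.2. The singular contribution

Let $\mathscr I$ be the set of $d$-dimensional subspaces that are spanned by vectors of $\Lambda$ and on which the determinant vanishes identically. This set may be infinite.

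**Theorem 1.2.** *For every lattice $\Lambda<\mathrm M_n(\mathbb R)$ that is not determinant-rational,*
$$
\lim_{T\to\infty}\frac{\#\{v\in\Lambda:\|v\|<T,\ \det v=0\}}{T^d}
=c^{\rm sing}_\Lambda:=\sum_{V\in\mathscr I}\frac{\operatorname{vol}_V\{v\in V:\|v\|<1\}}{\operatorname{covol}_V(\Lambda\cap V)}<\infty .
$$
*Consequently, if $\mathfrak e(\Lambda)=0$, then for all $a<b$,*
$$
N_\Lambda(a,b;T)\sim\big(\mathsf m(a,b)+c_\Lambda^{\rm sing}\mathbf 1_{\{0\in(a,b)\}}\big)T^d .
$$

### 1.3. Diophantine lattices

Near $F$, the constant $\kappa(P)$ lies between two negative powers of $\operatorname{ht}(P)$. This gives a simple sufficient condition.

**Corollary 1.3.** *There is $\delta=\delta(n)>0$ such that (1.1) holds whenever $\Lambda$ is not determinant-rational and*
$$
\operatorname{dist}(F,P)\gg\exp\big(-\operatorname{ht}(P)^\delta\big)\qquad(P\in\mathscr S). \tag{1.2}
$$
*Every non-determinant-rational lattice that is Diophantine in the sense of [KO1, Definition 3.5] satisfies (1.2).*

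The exponential scale cannot be improved. For $\mu>0$, let $\Lambda_\mu$ be the lattice of matrices with $(1,1)$-entry in $\mu\mathbb Z$ and all other entries in $\mathbb Z$.

**Theorem 1.4.** *Let $\mu>0$ be irrational. If $|\mu-p/q|\ge\exp(-q^{\delta})$ for some $\delta<1$ and all fractions with $q$ large, then $\Lambda_\mu$ satisfies (1.1). If $|\mu-p/q|\le e^{-q}$ for infinitely many fractions, then it does not. In particular, Corollary 1.3 is false for every $\delta>1$.*

### 1.4. Relation to earlier work

Kim and Oh prove (1.1) for their Diophantine lattices, which include the algebraic ones, and for $\mathrm{SO}(n)\times\mathrm{SO}(n)$-invariant norms [KO1, Theorems 1.1 and 3.7]. For $n\ge4$, their singular asymptotic also assumes an isotropic noncoincidence condition. Without a Diophantine hypothesis they obtain the inequality $\ge$ in Theorem 1.1(1) and the upper bound $O(T^{d+\varepsilon})$.

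For $n=2$, Eskin, Margulis and Mozes [EMM2] proved (1.1) when $\operatorname{dist}(F,P)\gg\operatorname{ht}(P)^{-A}$ for some $A$ and all $P\in\mathscr S$. Another proof is given in [KO2]. Examples of failure and the bound $O(T^2\log T)$ are in [EMM1]. To our knowledge, Theorem 1.1 and Corollary 1.3 are new already for $n=2$. We obtain no error terms; for Diophantine flat tori these are available in [LMW].

### 1.5. Main ideas

We follow the strategy of [DM, EMM1]: equidistribution in the space of lattices, together with a moment bound for a height function. From [Ki, KO1] we take four devices:

- omitting a downward-closed family of subspaces from the height;
- bounding intersections by the ordinary height and sums by the modified one;
- applying quantitative nondivergence in an exterior power;
- estimating matrices of nearly low rank by shells.

We do not use the moment or counting theorems of those papers. There are three new ingredients.

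1. *An exact local inequality.* The inverse covolume of a subspace is superharmonic for the relevant averages, with a power gain unless the subspace is nearly isotropic. The proof is elementary and replaces the singularity theory in [KO1].
2. *A moment bound for every lattice.* We split a trajectory at the last time its shortest subspace changes, and use descending induction on dimension. The omitted family depends on $T$ and contains every obstruction to avoidance, so no Diophantine condition is needed.
3. *Counting the omitted points.* Apart from isotropic subspaces, only the zeros of at most one split form $P_T$ can contribute at order $T^d$. They contribute $O(\kappa(P_T)T^d\log T)+o(T^d)$, and this order is attained at suitable scales.

### Organization of the paper

Section 2 lists the quoted results. Sections 3–5 treat local estimates, heights and avoidance. Section 6 counts nearly isotropic subspaces and zeros of split forms. Section 7 proves the moment bound, and Section 8 proves Theorems 1.1 and 1.2. Section 9 proves Corollary 1.3 and Theorem 1.4.

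## 2. Notation and quoted results

Let $E=\mathrm M_n(\mathbb R)=\mathbb R^n\otimes\mathbb R^n=\mathbb R^N$. Euclidean norms are written $|\cdot|$. After rescaling $\Lambda$ and possibly changing the sign of a basis vector, we assume $g\in\mathrm{SL}_N(\mathbb R)$. A form $P$ is evaluated at $v\in E$ as $P(g^{-1}v)$.

A subspace $V\subset E$ is *rational* if it is spanned by vectors of $\Lambda$. In that case $w_V$ denotes the wedge of a basis of $\Lambda\cap V$, so $|w_V|$ is its covolume. We put $w_{\{0\}}=1$.

The *isotropic* subspaces are $U\otimes\mathbb R^n$ and $\mathbb R^n\otimes U$, with $0\ne U\subsetneq\mathbb R^n$. For $0\ne V\subsetneq E$, let $\theta(V)$ be the distance in the Grassmannian from $V$ to the isotropic subspaces. Put $\theta(V)=1$ if $n\nmid\dim V$.

The groups $H=\mathrm{SL}_n(\mathbb R)^2$ and $K=\mathrm{SO}(n)^2$ act on $E$ by tensor products. For $\xi=(\xi',\xi'')\in\mathbb R^{2n-2}$, set
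$$
b_t=\operatorname{diag}(e^{-t},\dots,e^{-t},e^{(n-1)t}),\quad a_t=(b_t,b_t),\quad
u_{\xi'}=\begin{pmatrix}I&0\\ \xi'&1\end{pmatrix},\quad u_\xi=(u_{\xi'},u_{\xi''}).
$$
Then $a_tu_\xi a_{-t}=u_{e^{nt}\xi}$. We fix a cube $B=[-L_0,L_0)^{2n-2}$, with $L_0$ an integer as large as needed.

The letters $c,C$ denote positive constants that depend only on $n$ and may change from line to line. Implied constants may also depend on the norm, on $B$, on other fixed parameters, and on $g$. Up to and including Proposition 6.1, $\Lambda$ may be determinant-rational, and all estimates are uniform for $g$ in a compact set.

We use the following facts.

**(F1) Geometry of numbers** [Ca; EMM1, Lemma 5.6]. For rational $V,V'$,
$$|w_{V\cap V'}||w_{V+V'}|\le|w_V||w_{V'}|.$$
If the lattice points of a symmetric convex body $\mathcal B\subset V$ span $V$, their number is $\asymp\operatorname{vol}(\mathcal B)/|w_V|$. There are $O(X^C)$ rational subspaces with $|w_V|\le X$, and each has a lattice basis of length $O(X)$.

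**(F2) Remez inequality** [BG]. For a polynomial map $f\neq0$ of degree at most $\ell$ on a ball or cube, the set $\{|f|\le\varepsilon\sup|f|\}$ has relative measure $O(\varepsilon^{1/\ell})$.

**(F3) Isotropic subspaces.** A $d$-dimensional space of singular matrices is isotropic [Di]. The remaining assertions come from the skew Cauchy formula [KO1, §3.3 and Lemma 3.2]. For $0<i<N$, the module $\wedge^iE$ has no nonzero $H$-invariant vector. For $1\le k\le n-1$, the vectors in $\wedge^{kn}E$ fixed by one factor of $H$ form an irreducible submodule $\mathcal M$ of multiplicity one, defined over $\mathbb Q$. We call these two submodules *exceptional*. Their nonzero decomposable vectors are exactly the Plücker vectors of the isotropic subspaces of the two types. The same holds over $\mathbb C$.

**(F4) Expansion** [KO1, Lemma 7.2]. In a fixed finite-dimensional $H$-module without nonzero invariant vectors, $\sup_{\xi\in B}|a_tu_\xi w|\gg e^{ct}|w|$ for $t\ge0$.

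**(F5) Nondivergence for selected vectors** [KO1, Proposition 7.3], a consequence of [Kl]. Let $\xi\mapsto h(\xi)\in\mathrm{GL}(W)$ be polynomial. Let $\Upsilon$ be a set of primitive vectors of a lattice in $W$, and let $0<\varepsilon\le\rho\le1$. Then either
$$
\operatorname{Leb}\{\xi\in B:|h(\xi)w|\le\varepsilon\text{ for some }w\in\Upsilon\}\ll(\varepsilon/\rho)^c,
$$
or there are independent $w_1,\dots,w_r\in\Upsilon$ with $\sup_B|h(\xi)(w_1\wedge\dots\wedge w_r)|\le\rho^r$. The exponent depends only on the dimensions and the degree, and the implied constant only on these and $B$.

**(F6) Equidistribution.** If $\Lambda$ is not determinant-rational, then $H\Lambda$ is dense in the space of unimodular lattices [KO1, Theorem 2.10]. By Shah's theorem [Sh, Theorem 1.4], the image under $\xi\mapsto a_tu_\xi\Lambda$ of any absolutely continuous probability measure then converges weakly to Haar probability measure as $t\to\infty$.

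**(F7) Orbits.** An orbit of an algebraic action of $\mathrm{SL}_N$ is smooth and open in its Zariski closure. Fix a real point $x$ of the orbit. Every real point of the closure at a sufficiently small distance $\rho$ from $x$ is therefore $\gamma x$, with $\gamma\in\mathrm{SL}_N(\mathbb R)$ and $|\gamma-1|\ll\rho$.

## 3. Local estimates at the critical exponent

The purpose of this section is the following estimate for a single subspace.

**Proposition 3.1.** *Let $w$ be a unit Plücker vector of a subspace $0\ne V\subsetneq E$. For $t\ge0$ and $0<p<1$,*
$$
\int_B|a_tu_\xi w|^{-1}d\xi\ll\min\{1,e^{-ct}\theta(V)^{-C}\}, \tag{3.1}
$$
$$
\int_B|a_tu_\xi w|^{-p}d\xi\ll e^{-cp(1-p)t}. \tag{3.2}
$$

### 3.1. An inequality for positive forms

For a positive definite quadratic form $Q$ on $E$, let $Q_x(y)=Q(x\otimes y)$. With $dx$ the uniform probability measure on the sphere, put
$$
I(Q)=(\det Q)^{1/2n}\int_{S^{n-1}}(\det Q_x)^{-1/2}dx .
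$$

**Lemma 3.2.** *We have $I(Q)\le1$. Moreover, if $\eta=I(Q)$, there are positive definite forms $D,D'$ on $\mathbb R^n$ with $Q\le D\otimes D'\ll\eta^{-C}Q$.*

*Proof.* If $\phi$ is homogeneous of degree $-n$, then
$$\int_{S^{n-1}}\phi(hx)\,dx=|\det h|^{-1}\int_{S^{n-1}}\phi(x)\,dx. \tag{3.3}$$
Hence $I(Q)$ is unchanged when $Q$ is composed with $h\otimes1$, $h\in\mathrm{GL}_n(\mathbb R)$. We may assume $\det Q=1$.

Write $v=\sum v_j\otimes e_j$. Completing squares block by block gives
$$
Q(v)=\sum_{j=1}^nD_j\Big(v_j+\sum_{l>j}A_{jl}v_l\Big),\qquad\prod_j\det D_j=1,
$$
with each $D_j$ positive definite. By Gram–Schmidt,
$$
\det Q_x=\prod_j\min\{Q(x\otimes y):y_j=1,\ y_l=0\text{ for }l>j\}\ge\prod_jD_j(x).
$$
By (3.3), each $f_j(x)=(\det D_j)^{1/2}D_j(x)^{-n/2}$ has integral one. Since
$$\Phi(x):=(\det Q_x)^{-1/2}\le\prod_jf_j(x)^{1/n},$$
Hölder's inequality gives $I(Q)\le1$.

For the second assertion, compose $Q$ with a suitable $h\otimes1$, $\det h=1$, so that $f_1=1$. Hölder's inequality now gives $\int\Phi^{n/(n-1)}\le1$. Since $\int\Phi=\eta$, the set $\{\Phi\ge\eta/2\}$ has measure at least $(\eta/2)^n$. Applying (F2) to the homogeneous polynomial $\det Q_x$, we obtain
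$$
\det Q_x\ll\eta^{-C}\qquad(|x|=1). \tag{3.4}
$$

Simultaneous diagonalization shows that $Q\le Q''$ implies $Q''\le(\det Q'')Q$. We use this twice. First let $Q'(\sum e_j\otimes y_j)=\sum Q_{e_j}(y_j)$. Then $Q\le nQ'$, and $\det Q'\ll\eta^{-C}$ by (3.4). Hence $Q'\ll\eta^{-C}Q$.

Restrict this inequality to $x_0\otimes\mathbb R^n$, where $x_0=n^{-1/2}(1,\dots,1)$. It gives $D':=\sum_jQ_{e_j}\ll\eta^{-C}Q_{x_0}$, so $\det D'\ll\eta^{-C}$. Finally $Q\le nQ'\le n(1\otimes D')$, and the same observation gives $1\otimes D'\ll\eta^{-C}Q$. ∎

### 3.2. Proof of Proposition 3.1

Let $\Pi$ be the orthogonal projection onto $V$. Put $i=\dim V$, $\lambda=e^{nt}$ and $Q(v)=|\lambda^\Pi v|^2$, where $\lambda^\Pi=1+(\lambda-1)\Pi$. Then $(\det Q)^{1/2n}=e^{it}$.

For $k\in\mathrm{SO}(n)$, let $x=k^{-1}e_n$, and define $S:V\to\mathbb R^n$ by $Sv=v^{\intercal}x$. We have
$$|(b_tk\otimes1)v|^2=e^{-2t}\big(|v|^2+(\lambda^2-1)|Sv|^2\big)$$
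and $S^*y=\Pi(x\otimes y)$. Therefore
$$
|(b_tk\otimes1)w|^2=e^{-2it}\det\big(1+(\lambda^2-1)SS^*\big)=e^{-2it}\det Q_x .
$$
By Lemma 3.2,
$$
\eta:=\int_{\mathrm{SO}(n)}|(b_tk\otimes1)w|^{-1}dk=I(Q)\le1. \tag{3.5}
$$
The lemma also gives $\lambda^\Pi=\gamma h$, with $h\in\mathrm{GL}_n\otimes\mathrm{GL}_n$ and $|\gamma^{\pm1}|\ll\eta^{-C}$.

Define a symmetric involution $\Omega$ of $E\otimes E$ by
$$
\Omega\big((x\otimes y)\otimes(x'\otimes y')\big)=(x'\otimes y)\otimes(x\otimes y').
$$
It commutes with $h\otimes h$. So, for $Z=\Pi\otimes1+1\otimes\Pi$, we have $|\lambda^Z\Omega\lambda^{-Z}|\ll\eta^{-C}$.

Decompose $\Omega$ into blocks $\Omega_{rs}$ according to the eigenvalues $r,s\in\{0,1,2\}$ of $Z$. Conjugation multiplies $\Omega_{rs}$ by $\lambda^{r-s}$. Thus $|\Omega_{rs}|\ll\eta^{-C}/\lambda$ for $r>s$, and by symmetry also for $r<s$. It follows that
$$
|[Z,\Omega]|\ll\eta^{-C}\lambda^{-1}. \tag{3.6}
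$$

We claim that $[Z,\Omega]=0$ only if $V$ is isotropic. Take the partial trace of $Z=\Omega Z\Omega$ over the second copy of $E$. This gives $\Pi=A\otimes1+1\otimes A'$ with $A,A'$ symmetric $n\times n$ matrices. If neither were scalar, $\Pi$ would have at least three eigenvalues. So one is scalar, which proves the claim.

Łojasiewicz's inequality on the Grassmannian now gives $\theta(V)^C\ll|[Z,\Omega]|$. With (3.6), this yields $\eta\ll e^{-ct}\theta(V)^{-C}$. Averaging next over the second factor of $K$ does not increase the integral, by (3.5) for that factor. This proves (3.1) with $K$ in place of $\{u_\xi\}$.

For bounded $\xi'$, we have $|b_tu_{\xi'}y|\asymp|b_tky|$ for all $y\in\mathbb R^n$ whenever $k^{-1}e_n$ is proportional to $(\xi',1)$. So $b_tu_{\xi'}(b_tk)^{-1}$ and its inverse are bounded. The direction of $(\xi',1)$ has bounded density on the sphere, and (3.1) follows.

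By (F2), (F3) and (F4), $|a_tu_\xi w|\ge e^{ct}$ outside a set of measure $O(e^{-ct})$. On that set, apply Hölder's inequality and (3.1). This proves (3.2). ∎

## 4. Height functions and switching times

Here we pass from single subspaces to heights, and bound the number of lattice points of nearly low rank.

Let $\mathscr E$ be any set of proper rational subspaces. A nonzero rational subspace is *admissible* if it lies in no member of $\mathscr E$. A rational subspace containing an admissible one is admissible. Put
$$
\beta(h)=\max_{V\text{ admissible}}|hw_V|^{-1}\ge1\qquad(h\in H).
$$
For $\mathscr E=\emptyset$, this is the usual height $\alpha(h\Lambda)$. Let $\Lambda_{\mathscr E}$ be the set of nonzero lattice points lying in no member of $\mathscr E$.

### 4.1. The last switch

Take $\xi$ uniformly distributed in $B$, and let $t_0=(\log2)/n$. Let $\xi^{(j)}$ be the lower corner of the dyadic cube of side $2^{-j}$ containing $\xi$, and put $h_j=a_{jt_0}u_{\xi^{(j)}}$. The elements $h_{j+1}h_j^{-1}$ are bounded. For $m\ge j$,
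$$
a_{mt_0}u_\xi=a_{(m-j)t_0}u_\zeta h_j,\qquad\zeta=2^j(\xi-\xi^{(j)}). \tag{4.1}
$$
Here $\zeta$ is uniform in the unit cube and independent of $\xi^{(j)}$.

For $1\le i\le N$, let $\beta_i(j)$ be the maximum of $1$ and of $|h_jw_V|^{-1}$ over admissible $V$ of dimension $i$. Define $\alpha_i(j)$ in the same way using all rational subspaces. Thus $\alpha_0=\alpha_N=\beta_N=1$.

Fix $0<i<N$. If $\beta_i(j)>1$, let $V_j$ attain the maximum, with ties broken by a fixed ordering. Otherwise put $V_j=*$. Define
$$
Z_j=\begin{cases}\beta_i(j)&\text{if }V_j\ne*,\text{ and }j=0\text{ or }V_j\ne V_{j-1},\\0&\text{otherwise,}\end{cases}
\qquad G_{j,m}=\frac{|h_jw_{V_j}|}{|h_mw_{V_j}|},
$$
with $G_{j,m}=0$ if $V_j=*$.

The variables $V_j$ and $Z_j$ depend only on $\xi^{(j)}$. By (4.1), Proposition 3.1 bounds the moments of $G_{j,m}$ conditionally on $\xi^{(j)}$, with $V=h_jV_j$ and $t=(m-j)t_0$.

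**Lemma 4.1.** *For $p>0$,*
$$
\beta_i(m)^p\le1+\sum_{j\le m}Z_j^pG_{j,m}^p,\qquad
Z_j\ll\max_{1\le r\le\min(i,N-i)}\big(\alpha_{i-r}(j)\beta_{i+r}(j)\big)^{1/2}.
$$

*Proof.* If $V_m\ne*$, take the least $j$ with $V_j=\dots=V_m$. Then $\beta_i(m)=Z_jG_{j,m}$, which gives the first bound.

If $j=0$ or $V_{j-1}=*$, then $Z_j\ll1$. In the remaining case with $Z_j\neq0$, the subspaces $V_{j-1}$ and $V_j$ are distinct, and
$$|h_jw_{V_{j-1}}|\ll|h_{j-1}w_{V_{j-1}}|\le|h_{j-1}w_{V_j}|\ll|h_jw_{V_j}|.$$
Their sum is admissible. Apply the first inequality of (F1) in $h_j\Lambda$. ∎

As a first consequence we recover the subcritical moment bound of [EMM1, KO1].

**Proposition 4.2.** *For $0<p<1$ and $t\ge0$, we have $\int_B\alpha(a_tu_\xi\Lambda)^p\,d\xi\ll_p1$.*

*Proof.* Fix $m$, and let $M_i=\max_{j\le m}\mathbb E\,\alpha_i(j)^p$. Lemma 4.1, (3.2) and Cauchy–Schwarz give
$$M_i\le A\max_r(M_{i-r}M_{i+r})^{1/2}\qquad(0<i<N),$$
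with $A\ge2$ independent of $m$. If $M_iA^{-2i(N-i)}$ attained its maximum $M_*$ at some $0<i<N$, this would give $M_*\le A^{-1}M_*$. So the maximum is $M_0=M_N=1$. ∎

### 4.2. Matrices of nearly low rank

The next lemma is a horospherical version of the shell estimates in [KO1, §12.2].

**Lemma 4.3.** *Fix $D>0$. For $T=e^{2t}\ge2$ and $0\le\eta\le1$, the number of $v\in\Lambda_{\mathscr E}$ with $\|v\|\le T$, $|\det v|\le D$ and $|\operatorname{adj}v|\le\eta T^{n-1}$ is*
$$
\ll\big(\eta T^d+T^{d-n/2}\big)\sup_{k\in K}\int_B\beta(a_tu_\xi k)\,d\xi .
$$

*Proof.* Write $J$ for the supremum. For $L\gg1$, let $\mathcal B_L$ be the box in which the $(n,n)$-entry is $O(L)$ and all other entries are $O(1)$, with large fixed constants. Every linear section of $\mathcal B_L$ has volume $O(L)$. A nonempty subset of $\Lambda_{\mathscr E}$ has admissible span. So (F1) gives
$$
\#(h\Lambda_{\mathscr E}\cap\mathcal B_L)\ll L\beta(h). \tag{4.2}
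$$

Apply Gaussian elimination with complete pivoting. For one of finitely many signed permutations $k\in K$, it gives
$$kv=l\cdot\operatorname{diag}(s_1,\dots,s_n),\qquad |s_1|\ll T,\quad|s_{i+1}|\le2|s_i|,$$
where $l\in H$ is a bounded pair of lower unitriangular matrices.

Write $l=u_{\xi_0}l_0$ with $l_0$ block diagonal. Then $l_0$ commutes with $a_t$, normalizes $\{u_\xi\}$, and distorts $\mathcal B_L$ boundedly. After a bounded volume-preserving change of $\xi$, it suffices to examine $a_tu_\xi\operatorname{diag}(s_i)$. Its possibly nonzero entries are
$$
s_i/T,\quad T^{n/2-1}s_i\xi_i',\quad T^{n/2-1}s_i\xi''_i\quad(i<n),\qquad T^{n-1}\Big(s_n+\sum_{i<n}s_i\xi_i'\xi_i''\Big).
$$

Suppose first that $|s_{n-1}|\ge T^{1-n/2}$. Put $L=T^{n-1}/|s_1\cdots s_{n-1}|$. The denominator is the absolute value of a minor, so $L\ge1/\eta$. The matrix lies in $\mathcal B_L$ whenever $|\xi_i'|,|\xi_i''|\le T^{1-n/2}/|s_i|$ for all $i<n$. This is a bounded set of measure $\asymp T^{-d}L^2$. Integrating (4.2), we find $O(JT^d/L)$ vectors in each dyadic range of $L$. The total is $O(\eta JT^d)$.

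Suppose now that $|s_{n-1}|<T^{1-n/2}$. Take $|\xi_i'|,|\xi_i''|\le T^{-n/2}$ for $i\le n-2$, and $\xi'_{n-1}\in[1,2]$. Take $\xi''_{n-1}$ within $T^{-n/2}$ of $-s_n/(s_{n-1}\xi'_{n-1})$, read as $0$ if $s_{n-1}=0$. On this bounded set, of measure $\asymp T^{n/2-d}$, the matrix lies in $\mathcal B_1$. So there are $O(JT^{d-n/2})$ such vectors. ∎

**Corollary 4.4.** *The lattice $\Lambda$ contains $O(T^{d-1/2})$ matrices of rank at most $n-2$ and norm at most $T$.*

*Proof.* Take $\mathscr E=\emptyset$ and $\eta=0$. Since $\alpha(a_tu_\xi k\Lambda)\ll T^C$, Proposition 4.2 with $p$ close to $1$ gives $J\ll T^{1/2}$. ∎

## 5. Avoidance and rational models

We next identify what can make short, nearly isotropic subspaces frequent along a translate.

Let $\mathcal M\subset\wedge^{kn}E$ be exceptional. Let $\mathcal O$ be its $\mathrm{SL}_N$-orbit in the Grassmannian of $\wedge^{kn}E$, a variety defined over $\mathbb Q$. A *$(Y,\rho)$-model of degree $k$* is a subspace $\mathcal M'\in\mathcal O(\mathbb R)$ within distance $\rho$ of $\mathcal M$, in which $\mathcal M'\cap\wedge^{kn}\Lambda$ is a lattice of covolume at most $Y$. Either exceptional submodule is allowed. For small $\rho$, (F7) gives
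$$
\mathcal M'=\gamma^{-1}\mathcal M,\qquad\gamma\in\mathrm{SL}_N(\mathbb R),\quad|\gamma-1|\ll\rho. \tag{5.1}
$$
In particular, $\gamma V$ is isotropic whenever $w_V\in\mathcal M'$.

**Proposition 5.1.** *Fix $A\ge1$. Let $\mathscr V$ be a set of rational subspaces of dimension $kn$. Let $0<\varepsilon\le1$ and $t\ge C\log(1/\varepsilon)$, with $C$ sufficiently large. Then either*
$$
\operatorname{Leb}\{\xi\in B:|a_tu_\xi w_V|\le A\text{ and }\theta(a_tu_\xi V)\le A\varepsilon\text{ for some }V\in\mathscr V\}\ll\varepsilon^c,
$$
*or some $(\varepsilon^{-1},e^{-ct})$-model is spanned by vectors $w_V$ with $V\in\mathscr V$.*

*Proof.* The first half follows [KO1, Proposition 7.4]. We may assume that $\varepsilon$ is small, and treat the two types of isotropic subspace separately. Let $\pi$ be the orthogonal projection onto the corresponding $\mathcal M$. It commutes with $H$.

Put $\psi=\varepsilon\pi+(1-\pi)$. On the set in question, $|\psi a_tu_\xi w_V|\ll\varepsilon$. Apply (F5) with $\rho=\varepsilon^{1-1/(2\dim\wedge^{kn}E)}$. Either the measure bound holds, or there is a nonzero $\mathbf w=w_{V_1}\wedge\dots\wedge w_{V_r}$, with $V_j\in\mathscr V$, such that
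$$\sup_B|\psi a_tu_\xi\mathbf w|\le\varepsilon^{r-1/2}.$$
The map $\psi$ acts on $\wedge^j\mathcal M\otimes\wedge^{r-j}\mathcal M^\perp$ by $\varepsilon^j$. Hence
$$
\sup_B|a_tu_\xi\mathbf w|\le\varepsilon^{-1/2},\qquad
\sup_B|a_tu_\xi(\mathbf w-(\wedge^r\pi)\mathbf w)|\le\varepsilon^{1/2}. \tag{5.2}
$$

Apply (F4) to the complement of the invariant vectors. It shows that $|\mathbf w|\ll\varepsilon^{-1/2}$, and that $\mathbf w$ is within $O(\varepsilon^{1/2})$ both of $\wedge^r\mathcal M$ and of the invariant vectors. Also $|\mathbf w|\gg1$, since $\mathbf w$ is a nonzero lattice vector.

Let $\mathcal M'$ be the span of the $w_{V_j}$. Any limit of such spans as $\varepsilon\to0$ is a nonzero invariant subspace of $\mathcal M$, hence equals $\mathcal M$. So for small $\varepsilon$ we have $r=\dim\mathcal M$, and $\mathcal M'$ is the graph of a small linear map $\phi:\mathcal M\to\mathcal M^\perp$.

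The component of $\mathbf w$ in $\wedge^{r-1}\mathcal M\otimes\mathcal M^\perp\simeq\operatorname{Hom}(\mathcal M,\mathcal M^\perp)$ has norm $\asymp|\phi||\mathbf w|$. By multiplicity one, this module has no nonzero invariant vector. So (5.2) and (F4) give $|\phi|\ll e^{-ct}$.

Thus $g^{-1}\mathcal M'$ is a rational point of height $O(\varepsilon^{-1/2})$ within $O(e^{-ct})$ of $g^{-1}\mathcal M\in\mathcal O$. Fix integral homogeneous equations for the Zariski closure of $\mathcal O$. Their values at the primitive Plücker vector of $g^{-1}\mathcal M'$ are integers of size $O(\varepsilon^{-C}e^{-ct})$. They vanish if the constant in the hypothesis on $t$ is large enough. By (F7), $\mathcal M'\in\mathcal O(\mathbb R)$. Decreasing $c$ absorbs the implied constants. ∎

**Lemma 5.2.** *Suppose that $\rho$ is small and that a $(Y,\rho)$-model of degree $n-1$ is spanned by Plücker vectors of rational subspaces. Then some $P\in\mathscr S$ vanishes on these subspaces and satisfies $\operatorname{ht}(P)\ll Y^C$ and $\operatorname{dist}(F,P)\ll\rho$.*

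*Proof.* Take $\gamma$ from (5.1), and put $P=\det\circ\gamma g$ and $\Delta=\gamma\Lambda$. The vanishing and the distance bound are clear. By symmetry, suppose that $\mathcal M$ corresponds to the spaces $u^\perp\otimes\mathbb R^n$.

The Hodge dual of the Plücker vector of $u^\perp\otimes\mathbb R^n$ is proportional to $\bigwedge_j(u\otimes e_j)$. This identifies $\mathcal M$ with $\operatorname{Sym}^n\mathbb R^n$, and the Plücker line with $\mathbb Ru^n$. Hence the $u$ for which $u\otimes\mathbb R^n$ is $\Delta^*$-rational lie on no hypersurface of degree $n$.

These $u$ therefore include a basis $u_1,\dots,u_n$ and a vector with no zero coordinate in that basis. After scaling, the latter is $\sum u_j$. Write
$$\mathbb Q\Delta^*=\bigoplus_j u_j\otimes S_j,$$
where each $S_j$ is the $\mathbb Q$-span of a basis of $\mathbb R^n$. Rationality of $(\sum u_j)\otimes\mathbb R^n$ says that $\bigcap S_j$ has dimension $n$. So the $S_j$ coincide. Thus $\Delta$ is commensurable with a tensor product of lattices, and $P\in\mathscr S$.

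By (F3), an element of $\mathrm{SL}_N(\mathbb C)$ that stabilizes $\mathcal M$ permutes the spaces $u^\perp\otimes\mathbb C^n$. It therefore preserves their union $\{\det=0\}$. Hence $x^{-1}\mathcal M\mapsto[\det\circ x]$ is a well-defined $\mathbb Q$-morphism on $\mathcal O$. On each of finitely many open sets it is given by integral polynomials, so it increases heights at most polynomially. It sends $g^{-1}\mathcal M'$, of height $O(Y)$, to $P$. ∎

## 6. Nearly isotropic subspaces and zeros of split forms

This section contains the arithmetic counts. For $P\in\mathscr S$, let $\mathscr V(P)$ be the set of $d$-dimensional rational subspaces on which $P$ vanishes.

### 6.1. Nearly isotropic subspaces

**Proposition 6.1.** *There is $M=M(n)$ with the following property. Let $1\le Y\le R\le X$. Let $\mathscr V$ be the set of $d$-dimensional rational subspaces $V$ such that*

- *$R/2<|w_V|\le R$ and $\theta(V)\le X^{-M}$;*
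- *$V\notin\mathscr V(P)$ for every $P\in\mathscr S$ with $\operatorname{ht}(P)\le Y$ and $\operatorname{dist}(F,P)\le X^{-1}$.*

*Then $\#\mathscr V\ll RY^{-c}$.*

*Proof.* We may assume that $X$ is large. Split $\mathscr V$ into boundedly many parts, and use the symmetry between the factors and signed permutations. We may then assume that each $V$ is within $X^{-M}$ of $(\xi_V,1)^\perp\otimes\mathbb R^n$, with $\xi_V\in[-1,1]^{n-1}$.

Choose $t$ with $e^{dt}=R$, and let
$$B_V=\{\xi\in B:|\xi'-\xi_V|\le e^{-nt}\}.$$
This set has measure $\asymp1/R$. The matrix $u_{\xi_V}$ sends $(\xi_V,1)^\perp$ to $e_n^\perp$, on which $b_t$ acts by $e^{-t}$.

Let $\xi\in B_V$ and $h=a_tu_\xi$. For $M$ large, it follows that $|hw_V|\asymp1$, and that $hV$ is within $O(R^CX^{-M})$ of $z_V^\perp\otimes\mathbb R^n$ for a unit vector $z_V$.

We bound the overlap of the sets $B_V$. Suppose $\xi\in B_V\cap B_{V'}$ with $V\ne V'$. Distinct rational subspaces of covolume at most $R$ are $\gg R^{-2}$ apart. Hence $hV$ and $hV'$ are $\gg R^{-C}$ apart, and $|z_V\wedge z_{V'}|\gg R^{-C}$. For $M$ large, the Hodge duals then satisfy
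$$
|(*hw_V)\wedge(*hw_{V'})|\asymp|z_V\wedge z_{V'}|^n .
$$
The left side is the covolume of a rank-$2n$ subgroup of $(h\Lambda)^*$. As $\alpha$ is invariant under duality, it is at least $\alpha(h\Lambda)^{-1}$.

So the lines $\mathbb Rz_V$ are $\gg\alpha(h\Lambda)^{-1/n}$ apart in $\mathbb P^{n-1}(\mathbb R)$. Therefore $\xi$ lies in $O(\alpha(h\Lambda)^{1-1/n})$ of the sets $B_V$. With $\mathcal A=\bigcup B_V$, Hölder's inequality and Proposition 4.2 give
$$
\frac{\#\mathscr V}R\ll\int_{\mathcal A}\alpha(a_tu_\xi\Lambda)^{1-1/n}d\xi\ll\operatorname{Leb}(\mathcal A)^c .
$$

This suffices when $Y$ is bounded. Otherwise apply Proposition 5.1 with $\varepsilon=Y^{-\nu}$, where $\nu=\nu(n)$ is small. Its first alternative finishes the proof.

In the second alternative, a model of covolume at most $Y^\nu$ is spanned by vectors $w_V$, $V\in\mathscr V$. A nonzero wedge of these vectors has norm $\gg1$, so the model is within $O(R^CX^{-M})$ of $\mathcal M$. Lemma 5.2 then gives a split form of height at most $Y$, within $X^{-1}$ of $F$, that vanishes on a member of $\mathscr V$. This contradicts the definition of $\mathscr V$. ∎

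*From now on, $\Lambda$ is not determinant-rational.* In particular, $\operatorname{ht}(P)\to\infty$ as $P\to F$ in $\mathscr S$.

**Corollary 6.2.** $\sum_{V\in\mathscr I}|w_V|^{-1}<\infty$.

*Proof.* Take $Y=R$, and take $X$ so large that no rational form of height at most $R$ is within $X^{-1}$ of $F$. Then $O(R^{1-c})$ members of $\mathscr I$ have covolume in $(R/2,R]$. ∎

### 6.2. Zeros of a split form

Let $P\in\mathscr S$ be sufficiently close to $F$, and write $Y=\operatorname{ht}(P)$. Implied constants below are independent of $P$ unless indicated. By (F7), $P=\det\circ\gamma g$ with $|\gamma-1|\ll\operatorname{dist}(F,P)$. The unimodular lattice $\Delta=\gamma\Lambda$ is commensurable with a tensor product of lattices [KO1, Theorem 2.7]. We first make this effective, using maximal orders in the spirit of [IRS].

**Lemma 6.3.** *There are $h_1,h_2\in\mathrm{GL}_n(\mathbb R)$ and $q\in\mathbb N$, with $q,|h_1^{\pm1}|,|h_2^{\pm1}|\le Y^C$, such that*
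$$q\Gamma\subset\Delta\subset\Gamma,\qquad\Gamma=h_1\mathbb Z^n\otimes h_2\mathbb Z^n .$$

*Proof.* The annihilator of $\det$ in $\operatorname{End}(E)$ is $\mathfrak h=(\mathfrak{sl}_n\otimes1)\oplus(1\otimes\mathfrak{sl}_n)$. In the basis $\gamma g$, it is cut out by integral linear equations with coefficients $O(Y)$. By Cramer's rule it has a basis in $\operatorname{End}(\Delta)$ of norm at most $Y^C$.

By Cramer's rule again, some nonscalar endomorphism of $\mathfrak h$ commuting with $\operatorname{ad}\mathfrak h$ has an integral matrix of size at most $Y^C$. Its eigenspaces are the two simple ideals. These are rational because $P$ is split, so the eigenvalues are integers. Hence each ideal has a basis in $\operatorname{End}(\Delta)$ of norm at most $Y^C$.

Consequently the ring $\{x\in\mathrm M_n(\mathbb R):(x\otimes1)\Delta\subset\Delta\}$ has covolume at most $Y^C$. It is an order in a conjugate of $\mathrm M_n(\mathbb Q)$, so it lies in $\operatorname{End}(\Gamma_1)$ for some lattice $\Gamma_1<\mathbb R^n$. The latter ring has covolume one, so the index $q_1$ is at most $Y^C$. Define $\Gamma_2$ and $q_2$ similarly for the other factor.

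Put $q=q_1q_2$ and $\Gamma=\operatorname{End}(\Gamma_1\otimes\Gamma_2)\Delta$. Then $q\Gamma\subset\Delta\subset\Gamma$. Being stable under $\operatorname{End}(\Gamma_1\otimes\Gamma_2)$, the lattice $\Gamma$ is a multiple of $\Gamma_1\otimes\Gamma_2$.

Rescale the factors so that $\Gamma=\Gamma_1\otimes\Gamma_2$ and their covolumes are equal, hence at most one. Their first minima are then $O(1)$ and have product $\gg1/q$. By Minkowski's second theorem, all their successive minima lie between $Y^{-C}$ and $Y^C$. Reduced bases give $h_1,h_2$. ∎

Call a rational subspace *$T$-good* if it is spanned by lattice vectors of length at most $T^{2/3}$. For a $T$-good $V$ of dimension $d$ and large $T$, we have $|w_V|\le T^d$, and (F1) gives
$$
\#\{v\in\Lambda\cap V:\|v\|<T\}\asymp T^d/|w_V|. \tag{6.1}
$$

**Proposition 6.4.** *With $C$ sufficiently large, the following hold.*

1. *For $R\ge Y^C$, the number of $V\in\mathscr V(P)$ with $R/2<|w_V|\le R$ is $\asymp\kappa(P)R$.*
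2. *For $T\ge Y^C$, all but $O(T^{d-c})$ zeros $v\in\Lambda$ of $P$ with $\|v\|<T$ lie in $T$-good members of $\mathscr V(P)$.*
3. *$Y^{-C}\ll\kappa(P)\ll Y^{-c}$.*

*Proof.* By (F3), the members of $\mathscr V(P)$ are the spaces
$$V_u=\gamma^{-1}(h_1u^\perp\otimes\mathbb R^n),\qquad u\in\mathbb Z^n\text{ primitive},$$
and their analogues for the second factor. We have
$$
|\gamma w_{V_u}|=\iota(u)\,|\det h_1|^n|\det h_2|^{n-1}|h_1^{-\intercal}u|^n, \tag{6.2}
$$
where $\iota(u)\le q^N$ is the order of the image of $\Gamma\cap\gamma V_u$ in $\Gamma/\Delta$.

The reduction of $u^\perp\cap\mathbb Z^n$ modulo $q$ is $\{x:u\cdot x\equiv0\}$. So $\iota(u)$ depends only on $u$ modulo $q$. In each residue class, count primitive vectors in an ellipsoid by Möbius inversion. This gives
$$
\#\{V\in\mathscr V(P):|\gamma w_V|\le R\}=\kappa'R+O(Y^CR^{1-1/(2n)}),\qquad\kappa'\ge Y^{-C}.
$$
Since $\gamma$ is close to $1$, assertion (1) holds with $\kappa'$ in place of $\kappa(P)$.

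For (2), we sort matrices by their kernels, as in [Ka]. Write $\gamma v=h_1xh_2^\intercal$, with $x$ integral and $|x|\le T_1:=Y^{C_1}T$, where $C_1=C_1(n)$. Taking $C$ large makes $T_1/T$ as small a power of $T$ as we wish. Corollary 4.4 for $\Delta$ disposes of ranks at most $n-2$.

If $x$ has rank $n-1$, then $\operatorname{adj}x$ is a nonzero integer multiple of $u'u^\intercal$, where $u,u'$ are primitive left and right kernel vectors. By symmetry we may assume $|u|\ll T_1^{(n-1)/2}$.

Call $u$ *bad* if the last minimum of $u^\perp\cap\mathbb Z^n$ exceeds $T^{3/5}$. If $u$ is not bad, then $V_u$ is $T$-good. For $n=2$ there are no bad $u$ in our range.

For $n\ge3$, a bad $u$ with $|u|\asymp U$ is orthogonal to a primitive $z$ with $|z|\ll\lambda:=(UT^{-3/5})^{1/(n-2)}$. The number of these $u$ is
$$
\ll\sum_{0<|z|\ll\lambda}\frac{U^{n-1}}{|z|}\ll U^{n-1}\lambda^{n-1}
=U^n\big(UT^{-3(n-1)/5}\big)^{1/(n-2)}\ll U^nT^{-1/20}.
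$$
The columns of $x$ span $u^\perp$. So by (F1), each $u$ accounts for $O(T_1^d/U^n)$ matrices. Summing over dyadic $U$ gives $O(T_1^dT^{-1/20}\log T)$, which proves (2).

Now fix $P$ and let $T\to\infty$. By (2) and (6.1), the number of zeros of norm less than $T$ is $\ll T^d(\kappa'\log T+O_P(1))$. Conversely, the $O_P(T^{1/3})$ members of $\mathscr V(P)$ of covolume at most $T^{1/3}$ are $T$-good. Any two share $O(T^{d-1})$ lattice points of the ball. Their union therefore contains $\gg\kappa'T^d\log T$ such points for large $T$. Hence $\kappa(P)\asymp\kappa'$, which proves (1) and the lower bound in (3).

Finally, apply Proposition 6.1 with $\gamma g$ in place of $g$, with $Y/2$ in place of $Y$, and with $X$ large. No form of height at most $Y/2$ is then within $X^{-1}$ of $P$. Letting $R\to\infty$ gives $\kappa'\ll Y^{-c}$. ∎

## 7. A uniform moment bound and counting

We now choose the omitted family and count the points outside it.

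Fix exponents $\sigma>\tau>\sigma'>0$ depending only on $n$. The first is sufficiently small, and each of the others is sufficiently small in terms of its predecessor. For large $T=e^{2t}$, put
$$X=T^\sigma,\qquad Y=T^{\sigma'}.$$
Distinct rational forms of height at most $Y$ are $\gg Y^{-2}$ apart. So at most one $P\in\mathscr S$ satisfies
$$
\operatorname{ht}(P)\le Y,\qquad\operatorname{dist}(F,P)\le T^{-\tau}. \tag{7.1}
$$
We call it $P_T$ when it exists. Let $\mathscr E_T$ consist of:

- **(E1)** all rational $V$ with $\dim V\le d$ and $|w_V|\le X$;
- **(E2)** all rational $V$ with $w_V$ in a $(Y,T^{-\tau})$-model of degree at most $n-2$;
- **(E3)** all members of $\mathscr V(P_T)$, if $P_T$ exists.

We use the notation of Section 4 with $\mathscr E=\mathscr E_T$, and write $\Lambda_T=\Lambda_{\mathscr E_T}$.

### 7.1. The moment bound

**Proposition 7.1.** *There is $p>1$ such that $\int_B\beta(a_tu_\xi k)^p\,d\xi\ll1$, uniformly for large $T$ and $k\in K$.*

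*Proof.* Replacing $g$ by $kg$, we may take $k=1$. Let $m_T=\lceil t/t_0\rceil$. We show by descending induction on $i$ that there is $p_i>1$ with
$$\mathbb E\,\beta_i(m)^{p_i}\ll1\qquad(m\le m_T).$$
This is trivial for $i=N$.

Suppose it holds above $i$, with a common exponent $p>1$. Choose $p_0<1$ so close to $1$ that $1/p':=\frac12(1/p_0+1/p)<1$. Lemma 4.1, Proposition 4.2 and Hölder's inequality give
$$
\mathbb EZ_j^{p'}\ll1\qquad(j\le m_T). \tag{7.2}
$$

Fix $j\le m\le m_T$. Put $\ell=m-j$ and $\varepsilon=e^{-\nu\ell}$, where $\nu>0$ is small in terms of $\sigma'$. Let $\mathcal A$ be the event that $Z_j\ne0$ and $\theta(h_jV_j)<\varepsilon$. We claim that
$$
\mathbb P(\mathcal A)\ll\varepsilon^c. \tag{7.3}
$$

We may assume that $\mathcal A$ is nonempty, so $n\mid i$ and $i\le d$. On $\mathcal A$ we have $|h_jw_{V_j}|<1$, while $|w_{V_j}|>X$ by (E1). Hence $jt_0\ge c\sigma\log T$. Also $\varepsilon^{-1}\le T^{C\nu}$.

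So Proposition 5.1 applies at time $jt_0$ to the admissible subspaces of dimension $i$. Its second alternative would give a $(T^{C\nu},T^{-2\tau})$-model spanned by Plücker vectors of admissible subspaces. If $i<d$, these subspaces belong to (E2). If $i=d$, they belong to (E3) by Lemma 5.2. Both conclusions contradict admissibility, which proves (7.3).

Let $1<r<p'$. Since $G_{j,m}\ll e^{C\ell}$, estimate (3.1) gives
$$
\mathbb E\big[G_{j,m}^r\mid\xi^{(j)}\big]\ll e^{C(r-1)\ell}\min\{1,e^{-c\ell}\theta(h_jV_j)^{-C}\}.
$$
Split according to $\mathcal A$, and use (7.2), (7.3) and Hölder's inequality:
$$
\mathbb E\big[Z_j^rG_{j,m}^r\big]\ll e^{C(r-1)\ell}\big(e^{-c\ell+C\nu\ell}+e^{-c\nu(1-r/p')\ell}\big).
$$
For $\nu$ small, and then $r$ close to $1$, this decays exponentially in $\ell$. Summing over $j$ in Lemma 4.1 completes the induction with $p_i=r$. Finally, $\beta(a_tu_\xi)\asymp\max_i\beta_i(m_T)$. ∎

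### 7.2. Passage to norm balls

**Proposition 7.2.** *The constant $C_{\|\cdot\|}$ is finite, and for all $a<b$,*
$$
\limsup_{T\to\infty}\frac{\#\{v\in\Lambda_T:\|v\|<T,\ a<\det v<b\}}{T^d}\le\mathsf m(a,b)\le\liminf_{T\to\infty}\frac{N_\Lambda^\times(a,b;T)}{T^d}.
$$

*Proof.* Write $v=\begin{pmatrix}A&v^+\\v^-&*\end{pmatrix}$, with $A$ of size $n-1$. If $A$ is invertible, put
$$\xi(v)=\big(-v^-A^{-1},\,-(A^{-1}v^+)^\intercal\big).$$
On singular matrices with $\det A\neq0$, the pair $(A,\xi(v))$ is a coordinate system in which $\omega=|\det A|\,dA\,d\xi$.

Where $\det A$ is a minor of largest absolute value, $\xi(v)$ is bounded by Cramer's rule. Hence $\omega$ is finite on bounded sets. It is homogeneous of degree $d$, so the unit sphere of $\|\cdot\|$ is $\omega$-null.

Take nonnegative $\varphi\in C_c(\mathrm{GL}_{n-1}(\mathbb R))$, $\chi\in C_c(\mathbb R)$ and $\psi,\varrho\in C_c(\mathbb R^{2n-2})$, with $\int\psi=1$. Define
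$$f(v)=\varphi(A)(\det A)^2\psi(v^-,v^+)\chi(\det v).$$
Then $f\in C_c(E\setminus\{0\})$, and $\int f=\int\varphi(A)|\det A|\,dA\int\chi$.

The matrix $a_tu_\xi v$ has upper left block $A/T$. Its off-diagonal blocks are $T^{n/2-1}(v^-+\xi'A)$ and $T^{n/2-1}(v^++A\xi''^{\intercal})$. Taking these as new variables gives
$$
\int f(a_tu_\xi v)\varrho(\xi)\,d\xi=T^{-d}\varphi(A/T)\chi(\det v)\,\bar\varrho(v), \tag{7.4}
$$
where $\bar\varrho(v)$ is an average of $\varrho$ over points within $O(T^{-n/2})$ of $\xi(v)$.

Let $\widehat f$ be the Siegel transform of $f$. By (4.2), for every $L\ge1$,
$$
\sum_{v\in\Lambda_T}f(hv)-O\big(L^{1-p}\beta(h)^p\big)\le\min\{\widehat f(h\Lambda),L\}\le\sum_{v\in\Lambda}f(hv).
$$
Put $h=a_tu_\xi$ and integrate against $\varrho$. Apply (F6) to the middle term and Proposition 7.1 to the error term. Then let $L\to\infty$ and use Siegel's mean value formula. In (7.4), replace $\varrho$ by its supremum, or its infimum, over small balls. We obtain
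$$
\limsup_{T\to\infty}S_T(\Lambda_T)\le\int\varphi(A)|\det A|\,dA\int\varrho\int\chi\le\liminf_{T\to\infty}S_T(\Lambda),
$$
where $S_T(\Lambda')=T^{-d}\sum_{v\in\Lambda'}\varphi(A/T)\varrho(\xi(v))\chi(\det v)$.

In these sums, $v/T$ is within $O(T^{-n})$ of the singular matrix with coordinates $(A/T,\xi(v))$. Approximate from above and below by sums of products, and use a partition of unity and signed permutations. For every nonnegative $\Phi\in C_c(\{\operatorname{rank}\ge n-1\})$, this gives
$$
\limsup T^{-d}\sum_{v\in\Lambda_T}\Phi(v/T)\chi(\det v)\le\int\Phi\,d\omega\int\chi\le\liminf T^{-d}\sum_{v\in\Lambda}\Phi(v/T)\chi(\det v).
$$

The lower bound in the proposition follows by taking $\chi$ supported in $(a,b)\setminus\{0\}$. For the upper bound, majorize the compact set $\{\|v\|\le1,\ |\operatorname{adj}v|\ge\eta\}$. By Lemma 4.3 and Proposition 7.1, the remaining points number $O(\eta T^d+T^{d-1})$. Let $\eta\to0$. ∎

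## 8. Completion of the counting theorems

It remains to count the omitted points. Let $\mathscr G_T$ consist of the non-isotropic rational subspaces $V$ of dimension $d$ such that either

- $|w_V|\le X$ and $\theta(V)\le X^{-M}$, or
- $|w_V|>X$ and $V$ is a $T$-good member of $\mathscr V(P_T)$.

All members of $\mathscr G_T$ are $T$-good, by (F1). Put $\kappa_T=\kappa(P_T)$ if $P_T$ exists, and $\kappa_T=0$ otherwise. By Proposition 6.4(3), $\kappa_T\to0$.

### 8.1. The omitted points

**Lemma 8.1.** *Fix $D>0$. All but $o(T^d)$ of the points $v\in\Lambda\setminus\Lambda_T$ with $\|v\|<T$ and $|\det v|\le D$ lie in members of $\mathscr I\cup\mathscr G_T$.*

*Proof.* There are $O(X^C)$ subspaces in (E1). Those of dimension less than $d$ contribute $O(X^CT^{d-1})$ points.

Let $V$ in (E1) have dimension $d$ and $\theta(V)>X^{-M}$. By (F3) and Łojasiewicz's inequality, the supremum of $|\det|$ on the unit ball of $V$ is $\gg X^{-C}$. Around the points being counted, place disjoint balls in $V$ of a fixed radius. On these balls $|\det|\ll T^{n-1}$. By (F2), there are $O(X^CT^{d-1/n})$ of them.

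There are $O(Y^C)$ models in (E2). For each one, (5.1) maps the relevant points to matrices of rank at most $n-2$ in $\gamma\Lambda$. By Corollary 4.4, the total is $O(Y^CT^{d-1/2})$.

By Proposition 6.4(2), all but $O(T^{d-c})$ of the points in (E3) lie in $T$-good members of $\mathscr V(P_T)$. Each such member belongs to (E1), $\mathscr I$ or $\mathscr G_T$. Since $\sigma$ is small, the errors sum to $o(T^d)$. ∎

**Lemma 8.2.** $\sum_{V\in\mathscr G_T}|w_V|^{-1}\ll\kappa_T\log T+o(1)$.

*Proof.* A fixed non-isotropic subspace is not in $\mathscr G_T$ for large $T$. So all members have covolume at least some $R_0=R_0(T)\to\infty$.

We apply Proposition 6.1 for $R=2^{-j}X\ge R_0$. A split form of height at most $Y$ within $X^{-1}$ of $F$ satisfies (7.1), and so equals $P_T$. With height parameter $\min(R,Y)$, we see that the members outside $\mathscr V(P_T)$ contribute
$$\ll R_0^{-c}+Y^{-c}\log T=o(1).$$

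Suppose that $P_T$ exists, and let $Y_T=\operatorname{ht}(P_T)$, which tends to infinity. Let $C$ be the constant in Proposition 6.4. Then $Y_T^C\le X$.

With height parameter $\min(R,Y_T/2)$, Proposition 6.1 excludes no subspace. Hence the members of covolume at most $Y_T^C$ contribute
$$\ll R_0^{-c}+Y_T^{-c}\log Y_T=o(1).$$
The remaining members lie in $\mathscr V(P_T)$ and have covolume in $(Y_T^C,T^d]$. By Proposition 6.4(1), they contribute $O(\kappa_T\log T)$. ∎

We need one more bound. If $V$ is $T$-good, non-isotropic and of dimension $d$, then
$$
\#\{v\in\Lambda\cap V:\|v\|<T,\ \det v=0\}\ll T^{d-1/3}/|w_V|. \tag{8.1}
$$
Indeed, in a reduced basis the ball lies in a box with $O(T^d/|w_V|)$ integer points, all of whose sides are $\gg T^{1/3}$. The polynomial $\det|_V$ is nonzero by (F3). It therefore vanishes on a proportion $O(T^{-1/3})$ of these points.

### 8.2. Proof of Theorem 1.2

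Apply Proposition 7.2 to $(-\varepsilon,\varepsilon)$ and let $\varepsilon\to0$. This shows that $\Lambda_T$ has $o(T^d)$ singular points of norm less than $T$. By (8.1) and Lemma 8.2, the members of $\mathscr G_T$ contain $O(T^{d-1/3}\log T)$ such points. By Lemma 8.1, it remains to count the points in the union of $\mathscr I$.

Let $c_V$ be the summand in $c^{\rm sing}_\Lambda$. Then $c_V\asymp|w_V|^{-1}$, so the series converges by Corollary 6.2. A fixed $V\in\mathscr I$ contains $(c_V+o(1))T^d$ lattice points of the ball, and two distinct members share $O(T^{d-1})$. Taking finite subfamilies gives the lower bound.

For the upper bound, observe that the only members of $\mathscr I$ used in the proof of Lemma 8.1 are $T$-good. By (6.1), each contains $O(T^d/|w_V|)$ lattice points of the ball, uniformly. Dominated convergence gives the upper bound $c_\Lambda^{\rm sing}$.

The last assertion of the theorem follows from Theorem 1.1. ∎

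### 8.3. Proof of Theorem 1.1

Members of $\mathscr I$ contain no nonsingular matrices. So Proposition 7.2, Lemmas 8.1 and 8.2, and (6.1) give
$$
\mathsf m(a,b)-o(1)\le T^{-d}N_\Lambda^\times(a,b;T)\le\mathsf m(a,b)+O(\kappa_T\log T)+o(1). \tag{8.2}
$$
The implied constant does not depend on $a,b$. Assertion (4) follows because $\kappa_T\to0$. By (7.1), $\limsup\kappa_T\log T\le\mathfrak e(\Lambda)/\tau$, which proves (2).

For (1), it suffices to find arbitrarily large $T$ for which $P_T$ does not exist. Suppose that it exists for all large $T$. If $T\le T'\le2T$, then $P_T$ and $P_{T'}$ have height at most $(2T)^{\sigma'}$ and are within $2T^{-\tau}$ of each other. So they are equal. Hence $P_T$ is eventually constant and equals $F$, which is impossible.

For (3), we may assume $\mathfrak e(\Lambda)>0$. Take a sequence of split forms $P\to F$ with
$$\kappa(P)\log(1/\varepsilon)\to\mathfrak e(\Lambda),\qquad\varepsilon=\operatorname{dist}(F,P).$$
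Put $T=\varepsilon^{-1/(n+1)}$. By Proposition 6.4(3), $\operatorname{ht}(P)\ll(\log T)^C$.

Let $\mathscr V$ be the set of non-isotropic $V\in\mathscr V(P)$ with $X^{1/2}<|w_V|\le X$. Proposition 6.4(1) and Corollary 6.2 give
$$
\sum_{V\in\mathscr V}|w_V|^{-1}\gg\kappa(P)\log T-o(1).
$$
These subspaces are $T$-good. Their pairwise intersections contain $O(X^CT^{d-1})$ lattice points of the ball in total. By (6.1) and (8.1), their union contains
$$\gg\big(\kappa(P)\log(1/\varepsilon)-o(1)\big)T^d$$
nonsingular lattice points of norm less than $T$.

Each of these points is a zero of $P$, so $|\det v|\ll\varepsilon T^n=T^{-1}$. Fix a small $\eta>0$. For large $T$, none of them has determinant in $(a,-\eta)\cup(\eta,b)$. Add the lower bounds of Proposition 7.2 for these two intervals, and let $\eta\to0$. This proves (3).

The criterion for (1.1) follows from (1), (2) and (3). ∎

## 9. Diophantine lattices and examples

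We finish by comparing the criterion with explicit approximation conditions.

*Proof of Corollary 1.3.* Take $\delta$ smaller than the exponent $c$ in Proposition 6.4(3). Then (1.2) gives
$$\kappa(P)\log\frac1{\operatorname{dist}(F,P)}\ll\operatorname{ht}(P)^{\delta-c}\to0,$$
so $\mathfrak e(\Lambda)=0$.

Let $\mathcal M\subset\wedge^dE$ be the exceptional submodule of the spaces $u^\perp\otimes\mathbb R^n$. Let $\pi$ be its projection and $r=\dim\mathcal M$. The Diophantine condition of [KO1] includes the following requirement, for some fixed $A$. If $\mathbf w$ is a nonzero wedge of $r$ vectors $w_V$, then $\mathbf w-(\wedge^r\pi)\mathbf w$ either vanishes or has norm $\gg|\mathbf w|^{-A}$.

Let $P\in\mathscr S$ be close to $F$. Fix $r$ primitive vectors $u\in\mathbb Z^n$ whose $n$th powers form a basis of $\operatorname{Sym}^n\mathbb R^n$. Let $\mathbf w$ be the wedge of the corresponding vectors $w_{V_u}$ of §6.2. These form a basis of $\gamma^{-1}\mathcal M$. By (6.2),
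$$
0<|\mathbf w|\le\operatorname{ht}(P)^C,\qquad|\mathbf w-(\wedge^r\pi)\mathbf w|\ll\operatorname{dist}(F,P)\,|\mathbf w|.
$$
The difference is nonzero. Otherwise the $w_{V_u}$ would span $\mathcal M$, and Lemma 5.2 with $\rho=0$ would make $F$ split. Hence $\operatorname{dist}(F,P)\gg\operatorname{ht}(P)^{-C(A+1)}$, which implies (1.2). ∎

*Proof of Theorem 1.4.* In the natural basis of $\Lambda_\mu$, we have $F=F_0+\mu F_1$, where $F_1$ collects the monomials of $\det$ containing $x_{11}$. For a reduced fraction $p/q$ near $\mu$, the form $P_{p/q}=F_0+(p/q)F_1$ is split, and $\operatorname{dist}(F,P_{p/q})\asymp|\mu-p/q|$.

Let $u\in\mathbb Z^n$ be primitive. Computing column by column, the covolume of $u^\perp\otimes\mathbb R^n$ in $\Lambda_{p/q}$ is $p|u|^n/G(u)$, where
$$
1\le G(u):=\gcd(pu_1,qu_2,\dots,qu_n)\le\gcd(q,u_1)\gcd(p,u_2).
$$
The same formula holds for $\mathbb R^n\otimes u^\perp$. The mean of the last product over residue classes is at most the number of divisors of $pq$. So Proposition 6.4(1) gives, for every $\eta>0$,
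$$
q^{-1}\ll\kappa(P_{p/q})\ll_\eta q^{-1+\eta}. \tag{9.1}
$$
If $|\mu-p/q|\le e^{-q}$ infinitely often, the lower bound gives $\mathfrak e(\Lambda_\mu)>0$.

Conversely, suppose $\mathfrak e(\Lambda_\mu)>0$, and take $P\to F$ realizing the upper limit. By Proposition 6.4(3), $\operatorname{ht}(P)\operatorname{dist}(F,P)\to0$. Hence fixed integral linear equations for the plane $\langle F_0,F_1\rangle$ eventually vanish at $P$. So $P=P_{p/q}$ for some $p/q$. By (9.1),
$$\log\frac1{|\mu-p/q|}\gg_\eta q^{1-\eta}$$
along this sequence. This is incompatible with $|\mu-p/q|\ge\exp(-q^\delta)$ for any $\delta<1$.

Finally, choose $\mu$ whose continued fraction denominators satisfy $q_{j+1}\asymp e^{q_j}$. Then (1.1) fails, while $|\mu-p/q|\gg e^{-2q}$ for all fractions. Comparing ratios of two coefficients gives $\operatorname{dist}(F,P)\gg\exp(-2\operatorname{ht}(P))$ for all rational $P$. Thus (1.2) holds for every $\delta>1$. ∎

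## References

[BG] Yu. A. Brudnyi and M. I. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973), 344–355.

[Ca] J. W. S. Cassels, *An Introduction to the Geometry of Numbers*, Springer, 1971.

[DM] S. G. Dani and G. A. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993), 91–137.

[Di] J. Dieudonné, *Sur une généralisation du groupe orthogonal à quatre variables*, Arch. Math. 1 (1948), 282–287.

[EMM1] A. Eskin, G. Margulis and S. Mozes, *Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture*, Ann. of Math. 147 (1998), 93–141.

[EMM2] A. Eskin, G. Margulis and S. Mozes, *Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori*, Ann. of Math. 161 (2005), 679–725.

[IRS] G. Ivanyos, L. Rónyai and J. Schicho, *Splitting full matrix algebras over algebraic number fields*, J. Algebra 354 (2012), 211–223.

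[Ka] Y. R. Katznelson, *Singular matrices and a uniform bound for congruence groups of $\mathrm{SL}_n(\mathbb Z)$*, Duke Math. J. 69 (1993), 121–136.

[Ki] W. Kim, *Moments of Margulis functions and indefinite ternary quadratic forms*, arXiv:2403.16563.

[KO1] W. Kim and H. Oh, *Determinant values on lattices*, arXiv:2607.18038.

[KO2] W. Kim and H. Oh, *Quantitative Oppenheim in signature $(2,2)$ via determinant values*, arXiv:2607.18037.

[Kl] D. Kleinbock, *An extension of quantitative nondivergence and applications to Diophantine exponents*, Trans. Amer. Math. Soc. 360 (2008), 6497–6523.

[LMW] E. Lindenstrauss, A. Mohammadi and Z. Wang, *Quantitative equidistribution and the local statistics of the spectrum of a flat torus*, arXiv:2305.18261.

[Sh] N. A. Shah, *Limit distributions of expanding translates of certain orbits on homogeneous spaces*, Proc. Indian Acad. Sci. Math. Sci. 106 (1996), 105–125.
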